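\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\D}{\mathbb D}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}\newcommand{\cN}{\mathcal N}\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}\newcommand{\Conf}{\mathrm{Conf}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\title{Smirnov's observable beyond the Ising point:\\ interfaces and crossing probabilities\\ in the critical loop $O(n)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove conformal invariance in the critical loop $O(n)$ model on the hexagonal lattice for all $n$ in an interval $[1,1+\eps)$. At Nienhuis' point, Smirnov's parafermionic observable has the conjectured holomorphic scaling limit, the interfaces converge to SLE$_\kappa$ with $n=-2\cos(4\pi/\kappa)$, and the crossing probabilities for any number of boundary arcs converge to ratios of pure partition functions. More precisely, we show that the set of $n\in[1,2)$ for which the observable has its conjectured local behavior is open and contains the Ising value. The half of the Cauchy--Riemann equations that fails on the lattice is recovered from a Liouville theorem for SLE martingales with spin.
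\end{abstract}

The conformal invariance of critical Ising interfaces rests on a function that is both a martingale and discrete holomorphic. Chelkak and Smirnov \cite{CS} proved that this fermionic observable converges, which identifies the Dobrushin interface as SLE$_3$ \cite{CDHKS}. Izyurov \cite{Izy} adapted the observable to any number of plus, minus and free arcs, extending a theorem of Hongler and Kyt\"ol\"a \cite{HK}, and derived crossing formulae; see also \cite{PW23}. These proofs use s-holomorphicity, which is special to free fermions.

Ising domain walls on the hexagonal lattice are the case $n=1$ of the loop $O(n)$ model, in which every edge has weight $x$ and every loop has weight $n$. For $0\le n\le2$, the model is predicted \cite{Nie,KN} to be critical at $x=(2+\sqrt{2-n})^{-1/2}$, with interfaces converging to SLE$_\kappa$, $\frac83\le\kappa\le4$. Smirnov \cite{Smi06} defined his observable for all these $n$ and conjectured its limit. For $n\neq1$, however, it satisfies only half of the Cauchy--Riemann equations. This half was enough to compute the connective constant of the lattice \cite{DCS} and to prove crossing estimates for $1\le n\le 2$ \cite{DGPS}, but it does not determine the function. Conformal invariance has recently been announced for the six-vertex and random cluster models on the square lattice \cite{ADHLM,OAI}. For the critical loop $O(n)$ model, we know of no published convergence result with $n\ne1$.

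Here we prove that \emph{there is $\eps>0$ such that, for every $n\in[1,1+\eps)$, the observable and the interfaces have their conjectured scaling limits} (Theorems \ref{thm: open} and \ref{thm: conv}). In particular, in a quadrilateral of cross-ratio $u$ with alternating boundary conditions, the probabilities of the two ways to connect the corners tend to
\begin{equation*}
\frac{A(u)}{A(u)+A(1-u)}\ \text{ and }\ \frac{A(1-u)}{A(u)+A(1-u)},\qquad
A(u)=u^{\frac8\kappa-1}\,{}_2F_1\Big(\frac4\kappa,1-\frac4\kappa;\frac8\kappa;u\Big).
\end{equation*}
The number $\eps$ comes from compactness and is not explicit. We do not reach the whole interval $[1,2]$, and we say nothing about $n<1$.

The proof is an induction on the size of the domain. We do not compare the model with the Ising model at large scales, where the two differ. Assume instead that the observable is approximately conformal in all smaller domains. Then the interfaces are close to SLE. The defect in the missing Cauchy--Riemann equation is itself a martingale observable, and it has a non-trivial charge under rotation by $2\pi/3$. If it did not decay faster than the observable, a blow-up would produce an SLE martingale that a Liouville theorem excludes. So the defect does decay, the observable is conformal up to an error that vanishes at large scales, and the induction closes. Arguing by blow-up and a Liouville theorem is a classical device of elliptic regularity theory \cite{AL,Sim}. Our coupling across an interface is in the spirit of \cite{GPS}, and our Liouville theorem relies on Zhan's reversibility of whole-plane SLE \cite{Zhan}.

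Section \ref{sec: obs} introduces the observable and states the results. Section \ref{sec: bc} contains a priori estimates. Section \ref{sec: interfaces} draws consequences for interfaces from the induction hypothesis, Section \ref{sec: defect} bounds the defect, and Section \ref{sec: conv} closes the induction. Crossing probabilities are computed in Section \ref{sec: crossing}. The more standard proofs, including the facts needed at $n=1$, are in the Appendix.

\section{The observable and the main results}
\label{sec: obs}

Let $\T$ be the triangular lattice with unit edges, placed so that $0$ is the center of a triangle $T_0$. Write $B(r)$ for the disc of radius $r$ about $0$, and $\D=B(1)$. A \emph{domain} is a bounded simply connected open set whose boundary consists of edges of $\T$. Slits are allowed, and boundary edges and vertices are understood as prime ends. A configuration $\omega$ in a domain $\Omega$ draws, in some of its triangles, one circular arc joining the midpoints of two sides at right angles. This is the same as a subgraph of the hexagonal lattice. Its weight is $x^{|\omega|}n^{\#\text{loops}}$, where $|\omega|$ is the number of arcs. Throughout, $n\in[1,2)$ and
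$$
x=\frac1{\sqrt{2+\sqrt{2-n}}},\qquad \kappa=\frac{4\pi}{2\pi-\arccos(-n/2)}\in[3,4),\qquad \sigma=\frac{6-\kappa}{2\kappa},\qquad \beta=\frac{\kappa\sigma^2}2 .
$$

Let $Z_\Omega$ be the total weight of the configurations made of loops. For a boundary mid-edge $a$ and a mid-edge $z$, let $\Conf(\Omega,a,z)$ consist of the configurations made of loops and one path $\gamma$ from $a$ to $z$. Denote by $W(\gamma)$ the total counterclockwise turning of $\gamma$. \emph{Smirnov's observable} is
$$
F(z)=F_{\Omega,a}(z)=Z_\Omega^{-1}\sum_{\omega\in\Conf(\Omega,a,z)}x^{|\omega|}n^{\#\text{loops}}e^{-i\sigma W(\gamma)} .
$$
The same expression without the phase is denoted by $G_\Omega(a,z)$. The known half of the Cauchy--Riemann equations (\cite{Smi06}; see \cite[Section 4]{DGPS}) says that for each triangle of $\Omega$, with center $v$ and mid-edges $p$,
\begin{equation}
\label{eq: half}
\sum_p(p-v)F(p)=0 .
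\end{equation}

For $s=(\Omega,a)$ with $0\in\Omega$, let $\psi_s:\D\to\Omega$ be the conformal map with $\psi_s(0)=0$ and $\psi_s(1)=a$. We call $s$ a \emph{state} if its \emph{radius} $\rho(s)=|\psi_s'(0)|$ is at least $10$. Put $\theta(s)=\arg\psi_s'(0)-\arg\psi_s'(1)$, using a continuous branch. Let $\P_s$ be the probability measure, proportional to the weight, on configurations whose path goes from $a$ to one of the three mid-edges $p$ of $T_0$. With $w=W(\gamma)-\theta(s)$, define
$$
Y_s(p)=3\rho(s)^\beta\,\E_s\big[e^{-i\sigma w};\,\gamma\text{ ends at }p\big],\qquad
f(s)=\E_s\big[e^{-i\sigma w}\big],\qquad h(s)=\E_s\Big[\frac{\bar p}{|p|}e^{-i\sigma w}\Big].
$$
By (\ref{eq: half}),
\begin{equation}
\label{eq: Yfh}
Y_s(p)=\rho(s)^\beta\Big(f(s)+\frac p{|p|}h(s)\Big),
\end{equation}
so $h$ measures the failure of the other half of the equations. Rotating $s$ by $2\pi/3$ multiplies $h$ by $e^{-2\pi i/3}$, and reflecting $s$ conjugates $f$.

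Let $\cN$ be the set of $n\in[1,2)$ such that
$$
Y_s(p)/Y_{s'}(p')\to1\quad\text{as }\rho(s)\to\infty,\text{ uniformly over }p,p'\text{ and }\tfrac12\le\rho(s')/\rho(s)\le2 .
$$

\begin{theorem}
\label{thm: open}
The set $\cN$ is open in $[1,2)$ and contains $1$.
\end{theorem}

Let $\cS$ be the space of univalent maps $\psi:\D\to\C$ with $\psi(0)=0$, with locally uniform convergence. Its subsets $\{K^{-1}\le|\psi'(0)|\le K\}$ are compact. We write $s_k/R_k\to\psi$ if $R_k\to\infty$ and $\psi_{s_k}/R_k\to\psi$. This is Carath\'eodory convergence of marked domains of mesh $1/R_k$.

\begin{theorem}
\label{thm: conv}
Let $n\in\cN$ and $s_k/R_k\to\psi$, where $s_k=(\Omega_k,a_k)$.
\begin{enumerate}
\item Uniformly for $z=\psi(\zeta)$ in compact subsets of $\psi(\D)$,
\begin{equation}
\label{eq: limit}
\frac{F_{s_k}(R_kz)}{F_{s_k}(0)}\longrightarrow\Big(\frac{\psi'(0)}{(1-\zeta)^2\psi'(\zeta)}\Big)^{\sigma},
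\end{equation}
where $F$ is evaluated at any mid-edge of the triangle containing its argument.
\item Under $\P_{s_k}$, the radial driving function of $\psi_{s_k}^{-1}(\gamma)$ converges in law to $\sqrt\kappa B_t$, where $B_t$ is a standard Brownian motion.
\item Let $b_k$ be boundary mid-edges with $\psi_{s_k}^{-1}(b_k)\to\zeta_0\neq1$, and let $\gamma$ be the path of a random element of $\Conf(\Omega_k,a_k,b_k)$. Then $\psi_{s_k}^{-1}(\gamma)$ converges in law, uniformly up to reparametrization, to chordal SLE$_\kappa$ from $1$ to $\zeta_0$.
\end{enumerate}
\end{theorem}

The limit (\ref{eq: limit}) is a multiple of $\varphi'(z)^\sigma$, where $\varphi$ maps the domain onto a half-plane and the marked point to $\infty$. If $z=\psi_s(\zeta)$ is the center of another triangle, let $s^z$ be the state obtained by moving that triangle to $T_0$. At its mid-edges, $F_s$ is a positive multiple of $e^{-i\sigma\theta(s^z)}Y_{s^z}$. Composing $\psi_s$ with an automorphism of $\D$ gives
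\begin{equation}
\label{eq: theta}
\theta(s^z)-\theta(s)=\arg\big((1-\zeta)^2\psi_s'(\zeta)/\psi_s'(0)\big).
\end{equation}

\begin{lemma}
\label{lem: winding}
Let $s=(\Omega,a)$ and $s'=(\Omega',a')$ with $\Omega'\subset\Omega$, and let $\gamma$ be a possibly empty path from $a$ to $a'$ outside $\Omega'$. Put $\chi=\psi_s^{-1}\circ\psi_{s'}$, $t=\log(\rho(s)/\rho(s'))$ and $\xi=W(\gamma)+\theta(s')-\theta(s)$. Then $\xi$ is the value at $0$ of the branch of $\arg(\chi(\zeta)/\zeta)$ whose value at $1$ is the increment of $\arg\psi_s^{-1}$ along $\gamma$. If Brownian motion from $0$ leaves $\Omega'$ before $\Omega$ with a small probability $\eta$, then $t+|\xi|=O(\eta)$.
\end{lemma}

\begin{proof}
See Appendix.
\end{proof}

Explore the path under $\P_s$, stopping well before it reaches $T_0$. After $j$ steps, remove the closed triangles visited, and let $s_j$ consist of the component of $0$ and the tip. The configuration in that component has law $\P_{s_j}$. Hence, with $t_j,\xi_j$ as in Lemma \ref{lem: winding}, the processes
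\begin{equation}
\label{eq: mart}
e^{-i\sigma\xi_j}f(s_j),\qquad e^{-i\sigma\xi_j}h(s_j),\qquad e^{\beta t_j-i\sigma\xi_j}Y_{s_j}(p),\qquad e^{-i\sigma\xi_j}f(s_j)\frac{F_{s_j}(z)}{\sum_pF_{s_j}(p)}
\end{equation}
are martingales. In the last one, $z$ lies in a disc about $0$ that the path has not entered, and $f/\sum_pF(p)$ means $e^{i\sigma\theta}/\sum_pG(a,p)$.

The domain of $s_j$ differs from $\Omega$ slit along the path only by pieces cut off by crosscuts of bounded length. Thus, as $\rho(s)\to\infty$ and for bounded $t$, the pair $(t_j,\xi_j)$ is within $o(1)$ of the capacity and the driving function of $\psi_s^{-1}(\gamma)$. Likewise $\psi_{s_j}$ is asymptotic to $\psi_t(\zeta):=\psi_s(g_t^{-1}(e^{i\xi_t}\zeta))$, where $g_t$ is the radial Loewner chain.

By Beurling's estimate, the $\psi_s$-preimages of the triangles are uniformly small when $\rho(s)$ is large. We tacitly replace large discs, and $\psi_s$-images of fixed piecewise smooth regions, by their lattice approximations.

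\section{Estimates for general boundary conditions}
\label{sec: bc}

The curves are the domain walls of spins on the vertices of $\T$. For a finite set $A$ of vertices, let $\mu^-_A$ be the law of these spins when all spins outside $A$ are minus. Let $\Lambda_k$ be the lattice hexagon of radius $k$, and let $\mathsf c(n,k)$ be the $\mu^-_{\Lambda_{2k}}$-probability that a circuit of pluses surrounds $\Lambda_k$. By \cite[Theorem 1 and property P5]{DGPS}, $\inf_k\mathsf c(n,k)>0$ for each $n\in[1,2]$. We need this bound locally uniformly in $n$, and we will obtain that as part of the induction.

Fix $n_0\in[1,2)$, with parameters $\kappa_0,\beta_0$, and consider only $n$ close to $n_0$. Put $c_0=\frac12\min\{c_*,\inf_k\mathsf c(n_0,k)\}$, where $c_*>0$ is defined in Lemma \ref{lem: selfRSW} in terms of SLE$_{\kappa_0}$ alone. Let $D(n)\le\infty$ be the least $k$ with $\mathsf c(n,k)<c_0$. Then $D(n_0)=\infty$, and $D(n)\to\infty$ as $n\to n_0$.

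\emph{From now on, all domains have diameter at most $10D(n)$.} Gluing circuits by the FKG inequality gives the usual crossing estimates at all the scales involved. Constants $c,C$ are independent of $n$.

A \emph{boundary condition} on a domain $V$ is a set of boundary mid-edges, called legs, together with a pairing of them. Curves end exactly at the legs, and loops are counted after pairing. Under any of our measures, the conditional law in a subdomain $V$ that does not contain the end of the path has this form: the two legs leading to the endpoints are paired with each other. Spins in $\overline V$ are defined up to a global flip. Under $\P_s$ the pairing \emph{need not be planar}, so the comparison inequalities of \cite{DGPS} have to be extended.

If $E$ is a union of at most two boundary arcs, let $\mu_V^E$ be the measure with minus spins on $E$, plus spins on the rest of $\partial V$, and the two ends of each plus arc paired. Put $\mu_V=\mu_V^\emptyset$.

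\begin{lemma}
\label{lem: comp}
The measures $\mu_V^E$ satisfy the FKG lattice condition. Let $P$ correspond to any boundary condition with plus spins on $\partial V\setminus E$. Then $dP/d\mu_V^E$ is increasing and $dP/d\mu_V$ is decreasing.
\end{lemma}

\begin{proof}
Fix all spins but the one at an interior vertex $u$. Among the neighbors of $u$, let there be $d$ pluses and $2m$ sign changes. Let the pluses belong to $j$ distinct plus clusters of $\overline V\setminus\{u\}$. We claim that the odds of a plus at $u$ are at least
\begin{equation}
\label{eq: odds}
\Theta=x^{6-2d}\,n^{m+1-2j},
\end{equation}
with equality for $\mu_V^E$.

The power of $x$ and the case $m=0$ are clear. If $m\ge1$, the $2m$ curves arriving at the hexagon around $u$ form at least one loop when $u$ is plus, and at most $m$ loops when $u$ is minus. This proves the claim when $j=m$, in which case both bounds are attained for $\mu^E_V$.

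If $j<m$, two runs of plus neighbors are connected and form a circuit with $u$. Since $m\le3$, one side of this circuit contains a single run of minus neighbors. The curves inside the circuit are matched among themselves, so the two curves bordering that run are matched with each other. They form a separate loop exactly when $u$ is plus. Erasing them lowers $m$ by one and keeps $j$, and the claim follows by induction.

Changing any spin to plus does not decrease $\Theta$. Indeed, if the spin is not a neighbor of $u$, then $j$ cannot increase. If it is a neighbor, $m-2j$ drops by at most one, and $x^{-2}\ge2\ge n$. This gives the first two assertions. The third follows by exchanging plus and minus and taking $E=\partial V$.
\end{proof}

The odds under $\mu_A^-$ are also given by (\ref{eq: odds}), so Holley's criterion has the following consequence.
\begin{itemize}
\item[(D)] Let $S\subset A$ be a set of interior vertices of $V$ whose neighbors in $A\setminus S$ all lie on one plus arc of $\partial V$. Then, given everything else, the spins on $S$ dominate those under $\mu_A^-$.
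\end{itemize}
Indeed, a plus path in $A$ can leave $S$ only through that arc. The same holds for a disjoint union of domains, with one arc in each.

A \emph{quad} $Q$ is a domain whose boundary is divided into two opposite \emph{ends}, with union $E$, and two \emph{sides}. Let $\lambda(Q)$ be the extremal distance between the ends, and $d(Q)$ the least diameter of a curve in $Q$ joining them. Let $q(Q)$ be the $\mu_Q^E$-probability that the ends are connected by minuses. If the sides carry the same spin, a curve joins the ends with probability at most $q(Q)$, whatever happens outside $Q$.

\begin{lemma}
\label{lem: RSW}
\emph{(i)} In \emph{(D)}, let $A$ be an annulus with radii $1\le r<R$. The probability that $S$ contains a minus crossing of $A$ is at most $C(r/R)^c$.

\emph{(ii)} For every quad, $q(Q)\le C\lambda(Q)^{-c}$.

\emph{(iii)} If $K^{-1}\le\lambda(Q)\le K$ and $d(Q)\ge C(K)$, then $q(Q)\le1-c(K)$.
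\end{lemma}

\begin{proof}
See Appendix.
\end{proof}

\begin{lemma}
\label{lem: density}
Let $P$ be as in Lemma \ref{lem: comp} and let $S$ be a set of vertices. The marginals on $S$ satisfy $P\ge\mu_V^E(\text{no minus path joins $E$ to $S$})\cdot\mu_V$.
\end{lemma}

\begin{proof}
The density of the marginal of $P$ with respect to that of $\mu_V$ is decreasing, so it suffices to consider the event that $S$ is all plus. Its $P$-probability is at least its $\mu_V^E$-probability. Explore the minus clusters of $E$. If they miss $S$, what remains are subdomains with plus boundary spins, and the conditional probability of the event is at least its $\mu_V$-probability.
\end{proof}

\begin{lemma}
\label{lem: screen}
Let $\Omega_1\subset\Omega_2\subset\tilde\Omega\subset\Omega$ be domains, where $\Omega_1$ contains the triangles at both endpoints of the path. Consider the collection of curves meeting $\Omega_1$ in the models on $\Omega$ and on $\tilde\Omega$. Its two laws are within $\pi_1+\tilde\pi_1+\pi_2$ in total variation. Here $\pi_1,\tilde\pi_1$ are the probabilities that one of these curves leaves $\Omega_2$, and $\pi_2$ is the probability under $\mu:=\mu_{\Omega\setminus\overline\Omega_1}$ that a loop meets both $\Omega_2$ and $\Omega\setminus\tilde\Omega$.
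\end{lemma}

\begin{proof}
Fix an outcome contained in $\Omega_2$, and let $\mathcal C$ be the union of $\overline\Omega_1$ and the triangles of its curves. Let $T^+$ and $S^+$ be the events that no loop meets $\Omega\setminus\tilde\Omega$ and $\Omega_2$, respectively. The ratio of the two probabilities of the outcome is a constant times $\mu_{\Omega\setminus\mathcal C}(T^+)$. By FKG, this lies between $\mu(T^+)$ and $\mu(T^+\mid S^+)$. Exploring the loops that meet $\Omega\setminus\tilde\Omega$ gives $\mu(S^+)\ge(1-\pi_2)\mu(S^+\mid T^+)$. So the ratio varies by a factor of at most $(1-\pi_2)^{-1}$.
\end{proof}

The next lemma decouples two regions that the path has to join. A \emph{block} is an annulus $\{\eta<|z|<2\eta\}$ with $B(3\eta)\subset\Omega$, or the image of a half-annulus $\{\zeta\in\D:\eta<|\zeta-\zeta_0|<2\eta\}$, $|\zeta_0|=1$, $\eta<\frac1{10}$, under a conformal map onto $\Omega$. We require that the block, slightly enlarged, separate the endpoints of the path. We also require the triangles to be small relative to $\eta$ in the corresponding coordinate.

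\begin{lemma}
\label{lem: seal}
Consider two models with one path whose domains contain the same $J$ concentric blocks, with radii $\eta,4\eta,\dots$. Suppose that the domains and the endpoints differ only on one side of these blocks, called the near side. Then there is a coupling that succeeds with probability at least $1-(1-c)^J$, in the following sense. Both paths cross the boundary of some domain $\Omega'$, containing the far side, at the same point $a'$, and nothing else crosses it. In $\Omega'$ the two configurations coincide, and their conditional law is that of the model in $\Omega'$ with an endpoint at $a'$. Success is decided without looking at the far side.
\end{lemma}

\begin{proof}
Condition on everything outside one enlarged block, and fix a radial band across it, away from $\partial\Omega$. Apply Lemma \ref{lem: density} to a neighborhood $V$ of the band, with $E=\partial V$. The law of the spins on the band is at least $c\mu_V$. With $\mu_V$-probability at least $c$, the band contains a plus and a minus crossing in a prescribed order, and hence an arc $\Gamma$ of a curve that crosses the block. Thus there are weights, common to both models and of total mass at least $c$, that bound from below the probabilities that the various arcs $\Gamma$ are present.

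Condition on the presence of $\Gamma$ and remove its triangles. This leaves two quads joining the ends of the block, or one quad if the block is an annulus. In each quad the two sides have the same spin, say plus. For a half-annulus this follows from the prescribed order. For an annulus it holds because every circuit is crossed an odd number of times.

The extremal lengths of the quads are bounded above and below. By Lemmas \ref{lem: density} and \ref{lem: RSW}(iii), the law on the middle third of such a quad $Q$ is at least $c\mu_Q$, given everything outside $Q$. With $\mu_Q$-probability at least $c$, that third contains a plus path joining the sides. Take the one closest to the near side.

We have obtained events indexed by $\Gamma$ and these plus paths. Their probabilities are bounded below by common weights of total mass at least $c$. The events are disjoint, since the plus paths make $\Gamma$ the only arc that crosses the block. On each event, $\Gamma$ and the plus paths cut off a domain $\Omega'$ with a single leg, and the event places no condition on the inside of $\Omega'$.

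Accept each event with probability equal to its weight divided by its conditional probability, and couple the accepted parts. On rejection, the conditional law beyond the enlarged block is unchanged, and we pass to the next block.
\end{proof}

\section{Convergence of interfaces}
\label{sec: interfaces}

Given $n$ and $N\le\infty$, a domain is \emph{admissible} if it has at most $N$ triangles and diameter at most $10D(n)$. The induction hypothesis is as follows. For $r\ge100$, the pair $(n,N)$ is \emph{$(\eps,r)$-good} if $|n-n_0|\le\eps$ and
\begin{equation}
\label{eq: good}
|Y_s(p)/Y_{s'}(p')-1|\le\eps
\end{equation}
for all admissible $s,s'$ whose radii are at least $r$ and within a factor $2$ of each other.

By a \emph{sequence} we mean $(n_k,N_k,R_k)$ with $n_k$ convergent and $R_k\to\infty$. In the limit, $\kappa,\sigma,\beta$ refer to $\lim n_k$. A sequence is \emph{conformal} if, for each $K$, the left-hand side of (\ref{eq: good}) tends to zero uniformly over admissible states with radii in $[R_k/K,KR_k]$. For example, this holds if $(n_k,N_k)$ is $(\eps_k,r_k)$-good, $\eps_k\to0$ and $R_k/r_k\to\infty$.

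\begin{lemma}
\label{lem: tight}
If $\rho(s_k)\to\infty$, the driving functions under $\P_{s_k}$ are tight for locally uniform convergence.
\end{lemma}

\begin{proof}
Suppose that $|\xi|$ reaches $\eta$ at a time $t\le\eta'\ll\eta^2$. Then $\psi_s^{-1}(\gamma)$ has left the disc of radius $c\eta$ about $1$ while staying within $C\sqrt{\eta'}$ of $\partial\D$. It has therefore crossed one of the two half-annuli centered at $e^{\pm ic\eta/2}$ with radii $2C\sqrt{\eta'}$ and $c\eta/4$. By Lemma \ref{lem: RSW}(ii), the probability of this is small when $\eta'$ is small, uniformly over states of large radius. The Markov property completes the proof.
\end{proof}

\begin{proposition}
\label{prop: SLE}
Along a conformal sequence, assertions 2 and 3 of Theorem \ref{thm: conv} hold for admissible states.
\end{proposition}

\begin{proof}
By (\ref{eq: mart}), $e^{\beta t-i\sigma\xi_t}$ is a martingale for any subsequential limit $\xi$. It\^o's formula shows that $\xi$ is a continuous local martingale with quadratic variation $2\beta t/\sigma^2=\kappa t$. This is assertion 2.

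For the chordal path, Lemma \ref{lem: RSW}(i) bounds the conditional probability of an unforced crossing of an annulus. By \cite{KS}, the images of the paths in $\D$ are tight, and every limit is a Loewner curve, determined by its hulls. Compare the path with the one aimed at the triangle containing $\psi_{s_k}((1-\eta^2)\zeta_0)$. By Lemma \ref{lem: seal}, with probability at least $1-C\eta^c$ their images agree until they come within $\eta$ of $\zeta_0$. The hulls of the second path converge to those of radial SLE$_\kappa$. As $\eta\to0$, this stopped radial SLE$_\kappa$ converges to chordal SLE$_\kappa$ \cite{SW}.
\end{proof}

For $\kappa\in[3,4)$ we have $8/\kappa-1>\max\{1,4\beta\}$; the second inequality reads $\kappa^2-10\kappa+20<0$. Fix exponents
\begin{equation}
\label{eq: exponents}
\max\{1,4\beta_0\}<\alpha<8/\kappa_0-1,\qquad \beta_0<\nu<\alpha/4 .
\end{equation}
Note that $\alpha/4<1/2$. For a constant $L$ chosen in the next lemma, consider the property
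\begin{itemize}
\item[(A$_r$)] every admissible quad with $\lambda(Q)\ge L$ and $d(Q)\ge r$ has $q(Q)\le e^{-\pi\alpha(L+1)}$.
\end{itemize}

\begin{lemma}
\label{lem: arm}
There are $L,K,\eps_1$ such that every $(\eps_1,r)$-good pair satisfies \emph{(A$_{Kr}$)}.
\end{lemma}

\begin{proof}
Take $(\eps_k,r_k)$-good pairs with $\eps_k\to0$, and admissible quads with $d(Q_k)/r_k\to\infty$ and $\lambda(Q_k)\to\lambda\in[L,\infty]$. It suffices to prove that $\limsup q(Q_k)\le Ce^{-\pi(8/\kappa_0-1)\lambda}$ with $C$ independent of $L\ge2$. For $\lambda=\infty$, use Lemma \ref{lem: RSW}(ii). Otherwise the conformal radius $R_k$ at the center of $Q_k$ is at least $c(\lambda)d(Q_k)$, so the sequence is conformal.

Use the coordinate $(0,\lambda)\times(0,1)$ on $Q_k$. Let $\mathcal A$ be the event that minuses join the left end to the last unit square, and $\mathcal B$ the event that pluses join the sides within that square. By Lemma \ref{lem: RSW}(iii), $\mu^E_{Q_k}(\mathcal B\mid\mathcal A)\ge c$, so $q(Q_k)\le C\mu^E_{Q_k}(\mathcal A\mid\mathcal B)$. This conditional probability is at most the probability of $\mathcal A$ when only the left end is minus. By Proposition \ref{prop: SLE}, its upper limit is at most the probability that SLE$_{\kappa_0}$ between the two left corners reaches the last square. The latter is at most $Ce^{-\pi(8/\kappa_0-1)\lambda}$ by \cite[Proposition 3.1]{FL}.
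\end{proof}

We will use (A$_r$) in two ways. Cutting a half-annulus into pieces of ratio $e^{\pi(L+1)}$ gives the first.
\begin{itemize}
\item[(A$'$)] Take a half-annulus in $\D$ with small radii $\eta'<\eta$, centered on $\partial\D$ at distance more than $\eta$ from $1$. If $s$ is admissible and $\rho(s)/r$ is large enough, a curve crosses its $\psi_s$-image with probability at most $C(\eta'/\eta)^\alpha$, given everything outside.
\item[(A$''$)] In Lemma \ref{lem: RSW}(i), let $A$ have radii $r'\ge r$ and $R$ and lie in an admissible disc. If $\partial V$ contains a path across $A$, the bound improves to $C(r'/R)^{\alpha/2}$.
\end{itemize}
For (A$''$), cut $A$ into annuli of ratio $e^{2\pi(L+1)}$ and slit each along the path. This gives quads $Q$ with $\lambda(Q)\ge L$. As in (D), the spins on $S\cap Q$ dominate those under $\mu^E_Q$.

\begin{lemma}
\label{lem: selfRSW}
There is $c_*>0$, depending only on $\kappa_0$, such that $\liminf\mathsf c(n_k,R_k)\ge c_*$ for every conformal sequence in which $n_k\to n_0$ and $\Lambda_{2R_k}$ is admissible.
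\end{lemma}

\begin{proof}
With positive probability, SLE$_{\kappa_0}$ stays near any given simple curve joining its endpoints. Also, an interface is bordered by a plus path and a minus path. In a square quad, $\mu_Q^E$ dominates the two measures in which only one side is plus. Let their interfaces follow two curves that cross each other. By FKG, pluses join the sides with $\mu^E_Q$-probability at least $c_1-o(1)$.

Let $V\subset\Lambda_{2R_k}$ be $\Lambda_{3R_k/2}$ with a square of side $R_k/10$ attached, and let $E$ be the outer side of the square. The same argument, with two curves whose union surrounds $\Lambda_{R_k}$, gives a minus circuit in $\Lambda_{3R_k/2}\setminus\Lambda_{R_k}$ with $\mu_V^E$-probability at least $c_2-o(1)$. Given the circuit, a plus path in the square cuts off $E$ with probability at least $c_1-o(1)$. Given such a path, the circuit is no more likely than under $\mu_V$. After flipping all spins, we can take $c_*=c_1c_2$. Both factors are products of SLE$_{\kappa_0}$ probabilities.
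\end{proof}

\section{The missing Cauchy--Riemann equation}
\label{sec: defect}

The functions $f$ and $h$ are small because of cancellations. We therefore need to compare their values with errors that are small \emph{relative to their size}.

\begin{lemma}
\label{lem: compact}
Let a sequence satisfy \emph{(A$_{r_k}$)} with $R_k/r_k\to\infty$. Let $g$ be $f$ or $h$. Suppose that, for some $m_k\ge c(r_k/R_k)^\nu$ and all admissible $s$,
\begin{equation}
\label{eq: growth}
|g(s)|\le m_k\max\{1,(R_k/\rho(s))^\nu\}.
\end{equation}
\begin{enumerate}
\item Along a subsequence, there is a continuous function $\hat g$ on the set of limits of admissible states such that $g(s_k)/m_k\to\hat g(\psi)$ whenever $s_k/R_k\to\psi$.
\item Let $s=(\Omega,a)$ be admissible and $Cr_k\le r\le R_k$. Suppose that $B(r/2)\subset\Omega$ and that $a$ is joined to $0$ in $\Omega\cap B(2r)$. For $R\ge Cr$, let $\tilde s$ be obtained by keeping only the component of $0$ in $\Omega\cap B(R)$. Then
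\begin{equation}
\label{eq: local}
|g(s)-g(\tilde s)|\le Cm_k(R_k/r)^\nu(r/R)^c .
\end{equation}
If $B(R)$ is admissible, one can take $c=\alpha/4$.
\end{enumerate}
The same holds with $\nu$ replaced by any smaller positive exponent.
\end{lemma}

\begin{proof}
We have $g(s)=\E_s[X]$ for a unimodular function $X$ of the path. We first show that if $r_k\le r\le R_k$ and $B(r)\subset\Omega$, then
\begin{equation}
\label{eq: conditional}
\big|\E_s[X\mid\text{configuration outside }B(r)]\big|\le Cm_k(R_k/r)^\nu .
\end{equation}
Inside $B(r)$, one strand $\Gamma$ joins $\partial B(r)$ to $T_0$, and other strands join $\partial B(r)$ to itself. Given these other strands, $\Gamma$ is the path of the remaining state $s'$, so the conditional mean of $X$ has modulus $|g(s')|$. Conditioning on $\Gamma$ instead, we can apply (A$''$) in its complement. So for $r'\ge r_k$, the other strands reach $B(r')$ with probability at most $C(r'/r)^{\alpha/2}$. Sum (\ref{eq: growth}) over the dyadic values of $\rho(s')$, and use $|X|=1$ if the strands reach $B(r_k)$. Since $\nu<\alpha/2$, this gives (\ref{eq: conditional}).

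For assertion 2, apply Lemma \ref{lem: screen} to the components of $0$ in $\Omega\cap B(2r)$, $\Omega\cap B(\sqrt{rR})$ and $\Omega\cap B(R)$. Its three error terms are bounded by Lemma \ref{lem: RSW}(i), or by (A$''$) if $B(R)$ is admissible. Given the configuration outside $B(r/4)$, the mean of $e^{-i\sigma\theta}X$ is the same function of the coupled curves in both models. It is bounded by (\ref{eq: conditional}). Finally, $\theta(s)-\theta(\tilde s)=O((r/R)^{1/2})$ by Lemma \ref{lem: winding} and Beurling's estimate.

For assertion 1, by the Arzel\`a--Ascoli argument it suffices to show that $g(s_k)-g(s_k')=o(m_k)$ when $s_k/R_k$ and $s'_k/R_k$ have the same limit. Put
$$
\D(\eta',\eta)=B(1-\eta')\cup\{\zeta\in\D:|\zeta-1|<\eta\}.
$$
Take $\eta_3\ll\eta_2\ll\eta\ll1$. Apply Lemma \ref{lem: screen} to the $\psi_{s_k}$-images of
$$
\D(\eta/4,\eta/3)\subset\D(\eta_2,\eta/2)\subset\D(\eta_3,\eta).
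$$
Cover the boundary layers by discs of radii comparable to $\eta_2$ and $\eta_3$, and use (A$'$). For large $k$, the error is at most
$$
C\eta_2^{-1}(\eta_2/\eta)^\alpha+C\eta_3^{-1}(\eta_3/\eta_2)^\alpha .
$$
This can be made arbitrarily small because $\alpha>1$. The change of $\theta$ is small as well, since the map $\chi$ of Lemma \ref{lem: winding} is uniformly close to the identity.

Truncate $s_k'$ in the same way. The two conformal maps are close on compact sets, so the truncated domains can be chosen to agree outside the $2\eta$-neighborhood of $\zeta=1$. Apply Lemma \ref{lem: seal} to the blocks about $1$ with radii between $4\eta$ and $\sqrt\eta$. On success, the conditional means of $X$ are $e^{-i\sigma\xi}g(s'')$ for the same state $s''$, and $\xi=O(\sqrt\eta)$ in both models by Lemma \ref{lem: winding}. By (\ref{eq: conditional}), each exceptional event contributes at most $Cm_k$ times its probability. Letting $\eta\to0$ completes the proof.
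\end{proof}

\begin{proposition}[Liouville theorem]
\label{prop: Liouville}
Let $\kappa=\kappa_0$, and let $\hat h:\cS\to\C$ be a continuous function with the following properties.
\begin{enumerate}
\item $|\hat h(\psi)|\le C\max\{1,|\psi'(0)|^{-\nu}\}$ and $\hat h(e^{2\pi i/3}\psi)=e^{-2\pi i/3}\hat h(\psi)$.
\item For every $\psi$, the process $e^{-i\sigma\xi_t}\hat h(\psi_t)$ is a martingale when $\xi=\sqrt\kappa B$.
\item Let two simple curves from $\infty$ be stopped on first reaching $\overline{B(r)}$, $r\le1$. If they share a final arc and otherwise avoid $B(R)$, the values of $\hat h$ on their complements, marked at the tip, differ by at most $Cr^{-\nu}(r/R)^{\alpha/4}$.
\end{enumerate}
Then $\hat h\equiv0$.
\end{proposition}

\begin{proof}
Let $\gamma$ be whole-plane SLE$_\kappa$ from $\infty$ to $0$, lifted to the universal cover of $\C\setminus\{0\}$. Let $\psi_t$ map $\D$ onto $\C\setminus\gamma(-\infty,t]$, with $\psi_t(1)=\gamma(t)$ and $\psi_t'(0)=e^{-t+i\xi_t}$. The branch $\xi_t$ is obtained by continuing the argument from $\gamma(t)$ along the geodesic to $0$. Take $m\in\mathbb Z$, a smooth compactly supported function $\phi$, and a polynomial $P$ in the Taylor coefficients and their conjugates. Put
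$$
X=\int\phi(t)e^{i(\sigma-m)\xi_t}P\Big(\frac{\psi_t}{\psi_t'(0)}\Big)dt,\qquad M=e^{-i\sigma\xi_\tau}\hat h(\psi_\tau),
$$
where $\tau$ is the hitting time of $\overline{B(r)}$ and $r=e^{-J}$. The product $MX$ does not depend on the lift. For large $J$, optional stopping gives
\begin{equation}
\label{eq: test}
\E[MX]=\int\phi(t)\,\E\Big[\hat h(\psi_t)e^{-im\xi_t}P\Big(\frac{\psi_t}{\psi_t'(0)}\Big)\Big]dt .
\end{equation}

We claim that (\ref{eq: test}) vanishes. By the Stone--Weierstrass theorem, it will follow that $\hat h(\psi_t)=0$ almost surely for each $t$. Slit maps are dense and Brownian motion has full support, so the law of $\psi_t$ has full support in $\{|\psi'(0)|=e^{-t}\}$. Hence the claim implies the proposition. By rotation invariance, we may assume that $m\equiv-1\pmod3$. Then
$$
\tfrac\kappa2(\sigma-m)^2\ge\tfrac\kappa2(1+\sigma)^2=\beta+3 .
$$

By \cite{Zhan}, the reversal of $\gamma$ is whole-plane SLE$_\kappa$ from $0$ to $\infty$. Let $\xi^*$ be its lifted driving function, and fix the lift by requiring $\xi^*_{-J}\in[0,2\pi)$. For $u\ge-J$, let $\cG_u$ be generated by the reversed curve up to logarithmic capacity $e^u$. We show that, for $-J\le u\le0$,
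\begin{equation}
\label{eq: two}
\big|\E[X\mid\cG_u]\big|\le Ce^{3u/4},\qquad \E\big|M-\E[M\mid\cG_u]\big|\le Cr^{-\nu}(re^{-u})^{\alpha/4}.
\end{equation}

For the first bound, we may assume that $v=3u/4$ is large and negative. Let $\Phi(z)=z+O(e^v)$ map the complement of the reversed curve at time $v$ onto $\{|z|>e^v\}$. The part of $\gamma$ on which $X$ depends avoids a fixed disc $B(c)$. Modify $\Phi$ in $B(c/2)$ to get a $(1+O(e^v))$-quasiconformal homeomorphism of $\C$ that is the identity near $0$.

Let $\tilde\psi$ correspond to $\Phi(\gamma(-\infty,t])$. Then $\chi=\tilde\psi^{-1}\circ\Phi\circ\psi_t$ is a $(1+O(e^v))$-quasiconformal self-map of $\D$ fixing $0$ and $1$. It is conformal in fixed neighborhoods of $0$ and of $\partial\D$. Hence it is within $O(e^v)$ of the identity, together with its derivatives at $0$ and $1$. So $\xi_t$, the Taylor coefficients, the time parameter and its speed $|\chi'(1)|^2$ all change by $O(e^v)$, and $X(\gamma)=X(\Phi(\gamma))+O(e^v)$.

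By the Markov property, $X(\Phi(\gamma))$ is $e^{i(\sigma-m)\xi^*_v}$ times a bounded variable independent of $\cG_v$. Since $\xi^*_v-\xi^*_u$ is Gaussian with variance $\kappa(v-u)$, we get
$$
|\E[X\mid\cG_u]|\le C(e^v+e^{-3(v-u)})=2Ce^{3u/4}.
$$

For the second bound, take two conditionally independent continuations of the reversed curve after time $u$. By \cite[Theorem 1.2]{FL} and inversion, the probability that one of them enters $B(R)$ is at most $C(Re^{-u})^{(8/\kappa-1)/2}$. If neither does, the two values of $\xi_\tau$ differ by $O((r/R)^{1/2})$, as in Lemma \ref{lem: winding}. By property 3, the two values of $M$ then differ by at most $Cr^{-\nu}(r/R)^{\alpha/4}$. Summing over dyadic $R\in[r,e^u]$ proves (\ref{eq: two}).

Write $M_u=\E[M\mid\cG_u]$ and $M=M_{-J}+\sum_{u=-J}^{-1}(M_{u+1}-M_u)+(M-M_0)$. By (\ref{eq: two}),
$$
|\E[MX]|\le Cr^{-\nu}\Big(r^{3/4}+\sum_{u=-J}^{-1}(re^{-u})^{\alpha/4}e^{3u/4}+r^{\alpha/4}\Big)\le Cr^{\alpha/4-\nu}.
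$$
This tends to zero as $J\to\infty$, by (\ref{eq: exponents}).
\end{proof}

\begin{proposition}
\label{prop: defect}
There are $\eps_2\in(0,\eps_1]$ and $C$ such that, for every $(\eps_2,r)$-good pair, $|h(s)|\le C(r/\rho(s))^\nu$ for all admissible $s$.
\end{proposition}

\begin{proof}
We may assume that $N<\infty$. Put $\ell=\min\{\sqrt N,D(n)\}$. The disc $B(\ell/10)$ is admissible, and admissible states have radius $O(\ell)$. By optional stopping in (\ref{eq: mart}), it suffices to find $\eps_2$ and $K$ such that $|h(s)|\rho(s)^\nu\le(Kr)^\nu$ for admissible $s$ with $\rho(s)\le\ell/K$.

Suppose that this fails for $(\eps_k,r_k)$-good pairs with $\eps_k\to0$ and $K_k\to\infty$. Let $s_k$ maximize $|h(s)|\rho(s)^\nu$ among admissible states with $\rho(s)\le\ell_k/K_k$. Put $R_k=\rho(s_k)$ and $m_k=2|h(s_k)|$. Since $|h|\le1$, we have $R_k>K_kr_k$, so the sequence is conformal. Since $\ell_k/R_k\to\infty$, every $\psi\in\cS$ is a limit of admissible states.

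The bound (\ref{eq: growth}) holds by maximality for $\rho(s)\le R_k$, and then by optional stopping for larger radii. Lemmas \ref{lem: arm} and \ref{lem: compact} give a continuous limit $\hat h$ on $\cS$, with $|\hat h|=\frac12$ at a limit point of $s_k/R_k$. It has property 1 of Proposition \ref{prop: Liouville}. Property 2 follows from (\ref{eq: mart}) and Proposition \ref{prop: SLE}. Property 3 follows from (\ref{eq: local}), applied to lattice approximations of the two slit domains that agree in $B(R/2)$. Hence $\hat h\equiv0$, a contradiction.
\end{proof}

\section{Convergence of the observable}
\label{sec: conv}

Choose $c'\in(0,\frac12)$ so that (\ref{eq: local}) holds with $c=c'$, and so that the coupling of Lemma \ref{lem: seal} between radii $r$ and $R$ fails with probability at most $C(r/R)^{c'}$. This exponent comes from Section \ref{sec: bc} alone. Fix $\nu'\in(\beta_0,\nu)$ with $\nu'<\beta_0+c'/4$. We consider only $n$ so close to $n_0$ that $\beta<\nu'<\beta+c'/3$.

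\begin{lemma}
\label{lem: rigid}
Let a sequence satisfy the hypotheses of Lemma \ref{lem: compact} for $g=f$, with exponent $\nu'$. Suppose that (\ref{eq: limit}) holds for admissible states. Suppose also that each subsequential limit $\hat f$ is real, does not change sign, and is not identically zero. Then the sequence is conformal.
\end{lemma}

\begin{proof}
By (\ref{eq: limit}), $h=o(f)$. So by (\ref{eq: Yfh}) it suffices to prove that $\hat f(\psi)|\psi'(0)|^\beta$ is constant. Assume $\hat f\ge0$, let $s_k/R_k\to\psi$, and stop the path at the time $\tau$ at which it reaches $B(\eta R_k)$. By Lemma \ref{lem: tight}, we may pass to a joint limit of $\xi$ and $\tau$. Put $f_t=\hat f(\psi_t)$. By (\ref{eq: mart}) and (\ref{eq: limit}), for small $\zeta$ the process
$$
f_te^{-i\sigma\xi_t}\Big(\frac{e^{-t}g_t'(\zeta)}{(1-e^{-i\xi_t}g_t(\zeta))^2}\Big)^\sigma
$$
is a bounded continuous martingale up to time $\tau$.

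Loewner's equation gives $g_t(\zeta)=e^t(\zeta+y_t\zeta^2+\dots)$ with $\dot y_t=2e^{t-i\xi_t}$. The first two Taylor coefficients show that $f_te^{-i\sigma\xi_t}$ and its product with $y_t+e^{t-i\xi_t}$ are martingales. Integrating by parts, so is $f_te^{3t-i(1+\sigma)\xi_t}$. While $f_t>0$, the real parts in It\^o's formula show that the drift of $df_t/f_t$ equals both
$$
\tfrac12\sigma^2\,d\langle\xi\rangle_t\qquad\text{and}\qquad\tfrac12(1+\sigma)^2\,d\langle\xi\rangle_t-3\,dt .
$$
Hence $d\langle\xi\rangle_t=\kappa\,dt$, and the drift is $\beta\,dt$. If $f_T=0$, then $f_t\cos\sigma(\xi_t-\xi_T)$ is a nonnegative martingale started from zero, until $\xi$ has moved by $1$. So $f_t$ stays at zero. Therefore $f_te^{-\beta t}$ is a martingale, and
\begin{equation}
\label{eq: positive}
\hat f(\psi)|\psi'(0)|^\beta=\lim_{k\to\infty}\E_{s_k}\big[m_k^{-1}f(s_\tau)(\rho(s_\tau)/R_k)^\beta\big].
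\end{equation}

The variable in (\ref{eq: positive}) is $O(\eta^{\beta-\nu'})$. Take two initial states and couple them by Lemma \ref{lem: seal}. With probability $1-O(\eta^{c'/2})$, the two paths coincide from before their first visit to $B(\sqrt\eta R_k)$. On that event, (\ref{eq: local}) and Lemma \ref{lem: winding} show that the two variables differ by $O(\eta^{\beta-\nu'+c'/2})$. Since $\beta-\nu'+c'/2>0$, letting $\eta\to0$ proves the lemma.
\end{proof}

The next proposition turns a fixed error in (\ref{eq: good}) into a vanishing one.

\begin{proposition}
\label{prop: improve}
There is $\eps_3>0$ with the following property. Let $(n_k,N_k,R_k)$ be a sequence in which all pairs $(n_k,N_k)$ are $(\eps_3,r)$-good for the same $r$. Suppose that $|f(s_0)|$ stays bounded below for one fixed admissible state $s_0$ with $\rho(s_0)\ge r$. Then (\ref{eq: limit}) holds for admissible states, and the sequence is conformal.
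\end{proposition}

\begin{proof}
Take $\eps_3\le\eps_2$ so small that $2\eps_3<\min\{\beta,\nu'-\beta\}$ whenever $|n-n_0|\le\eps_3$. Iterating (\ref{eq: good}) over dyadic scales gives $|f(s)|\ge c\rho(s)^{-\nu'}$ for $\rho(s)\ge r$. It also gives (\ref{eq: growth}) with exponent $\nu'$, where $m_k$ is comparable to the values of $|f|$ at radius $R_k$. Thus Lemma \ref{lem: compact} applies to $f$ at any scale tending to infinity, and its limits do not vanish. Comparing a state with its mirror image shows that $\arg(\pm f)=O(\eps_3)$, with one sign for all states of radius at least $r$. By Proposition \ref{prop: defect},
\begin{equation}
\label{eq: ratio}
|h(s)/f(s)|\le C\rho(s)^{\nu'-\nu}.
\end{equation}

Let $s_k/R_k\to\psi$. We first show that $F_{s_k}(R_kz)/F_{s_k}(0)$ has holomorphic, non-vanishing subsequential limits. By (\ref{eq: half}), the rule $\Phi(v')-\Phi(v)=F(\frac{v+v'}2)(v'-v)$ defines a function on the vertices, which we extend affinely to the triangles. On each triangle, $\partial\Phi$ is the mean of the three values of $F$, and $|\bar\partial\Phi/\partial\Phi|$ is the ratio (\ref{eq: ratio}) for the corresponding state.

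Consider a disc in the bulk whose radius is a small multiple of $R_k$. By (\ref{eq: theta}), $\arg\partial\Phi$ varies there by less than $\pi/2$. So $\Phi$ is injective there, and $K$-quasiconformal with $K=1+O(R_k^{\nu'-\nu})$. Normalize $\Phi$ so that the concentric disc of half the radius has an image of diameter $R_k$. The H\"older estimate for quasiconformal maps gives $|F|\le CR_k^{1-1/K}=O(1)$ on that smaller disc.

Subtracting the Cauchy transform of $\bar\partial\Phi$ over the smaller disc makes $\Phi$ holomorphic there. It changes the increments along edges by $O(R_k^{\nu'-\nu}\log R_k)=o(1)$. Along a subsequence, the rescaled maps $\Phi$ converge to a conformal map, and therefore $F$ converges locally uniformly to its derivative. Chaining such discs proves the claim.

By (\ref{eq: theta}), the quotient of such a limit by the right-hand side of (\ref{eq: limit}) has argument $\Xi(z)-\Xi(0)$, where
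$$
\Xi(z)=\lim_{k\to\infty}\arg\big(\pm f(s_k^{R_kz})\big).
$$
So $\Xi$ is a bounded harmonic function. Suppose first that $\psi(\D)$ is a polygon with sides in the lattice directions, approximated by lattice polygons. Let $z$ approach an interior point of a side, other than the marked point. The rescaled states $s_k^{R_kz}$ then converge to a half-plane marked at $\infty$. Their mirror images in the normal to that side have the same limit. Reflection conjugates $f$, so Lemma \ref{lem: compact}, applied along a diagonal sequence, shows that $\Xi(z)\to0$. Hence $\Xi\equiv0$.

Thus $\hat f$ is real on polygons. Every limit of admissible states is approximated from inside by polygons, so $\hat f$ is real everywhere. Then $\Xi\equiv0$ for every $\psi$, which proves (\ref{eq: limit}). Lemma \ref{lem: rigid} completes the proof.
\end{proof}

\begin{lemma}
\label{lem: start}
Let $n_0\in\cN$ and $\eps>0$. There is $r$ such that, for each $R$ and all $n$ close enough to $n_0$, (\ref{eq: good}) holds for all states whose radii lie in $[r,R]$ and are within a factor $2$ of each other.
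\end{lemma}

\begin{proof}
Choose $r$ so that $(n_0,\infty)$ is $(\eps/20,r/2)$-good. Run the path until it is about to enter the component of $0$ in $\Omega\cap B(KR)$. By Lemma \ref{lem: winding}, $t+|\xi|=O(K^{-1/2})$ at that time. So $Y_s(p)$ is an average of the quantities $(1+O(K^{-1/2}))Y_{s'}(p)$ over the stopped states $s'$.

By Lemmas \ref{lem: screen}, \ref{lem: RSW}(i) and \ref{lem: winding}, truncating $s'$ at a large enough radius changes $Y_{s'}(p)$ arbitrarily little, uniformly in $n$ and $s'$. There are finitely many truncated states, and for each of them $Y$ is continuous in $n$. At $n_0$, the values of $|Y|$ at radii in $[r/2,R]$ are bounded below. Hence, for $K$ large and $n$ close to $n_0$, the values of $Y_s(p)$ at $n$ and at $n_0$ have relative difference at most $\eps/4$.
\end{proof}

The input from the Ising model is the following. Note that $\beta=3/8$ at $n=1$.

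\begin{lemma}
\label{lem: Ising}
Let $n=1$. Then assertions 1 and 3 of Theorem \ref{thm: conv} hold. If $s_k$ are lattice approximations of a polygon, then $\arg f(s_k)\to0$. Finally, there are states of arbitrarily large radius with $|f(s)|\ge c\rho(s)^{-3/8}$.
\end{lemma}

\begin{proof}
See Appendix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: open}]
Let $n_0\in\cN$, and take $r$ from Lemma \ref{lem: start} with $\eps=\eps_3$. Fix a state $s_0$ of radius at least $r$. Then $|f(s_0)|$ is bounded below for $n$ near $n_0$.

We claim that $(n,\infty)$ is $(\eps_3,r)$-good for all $n$ close to $n_0$. Otherwise there are $n_k\to n_0$ and $N_k<\infty$ such that $(n_k,N_k)$ is good but $(n_k,N_k+1)$ is not. Take two states with at most $N_k+1$ triangles that violate (\ref{eq: good}), and let $R_k$ be the radius of one of them. By Lemma \ref{lem: start}, $R_k\to\infty$. By Proposition \ref{prop: improve}, the sequence $(n_k,N_k,R_k)$ is conformal. One step of the martingale (\ref{eq: mart}) expresses the two values of $Y$ as averages of $(1+o(1))Y_{s'}$ over states $s'$ with at most $N_k$ triangles. So their ratio tends to $1$, a contradiction.

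Next, $D(n)=\infty$ for all $n$ close to $n_0$. Otherwise take $n_k\to n_0$ with $D(n_k)<\infty$. The sequence $(n_k,\infty,D(n_k))$ is conformal by Proposition \ref{prop: improve}. Then Lemma \ref{lem: selfRSW} contradicts $\mathsf c(n_k,D(n_k))<c_0\le c_*/2$.

Thus, for fixed $n$ close to $n_0$, all domains are admissible. By Proposition \ref{prop: improve}, every sequence $(n,\infty,R_k)$ is conformal. This means that $n\in\cN$, so $\cN$ is open.

It remains to show that $1\in\cN$. Take $n=n_0=1$. The proof of Lemma \ref{lem: arm} used goodness only through the convergence of chordal paths, so Lemma \ref{lem: Ising} gives (A$_r$) for some $r$. Put
$$
S(R)=\sup\{|f(s)|\rho(s)^{\nu'}:\rho(s)\le R\}.
$$
Call $R$ a \emph{record} if some state with radius in $[R/2,R]$ attains at least $S(R)/2$. Since $\nu'>3/8$, Lemma \ref{lem: Ising} gives $S(R)\to\infty$, so there are arbitrarily large records.

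Along any sequence of records $R_k\to\infty$, the bound (\ref{eq: growth}) holds with exponent $\nu'$ and $m_k=2S(R_k)R_k^{-\nu'}$. The limits $\hat f$ are not identically zero. They are nonnegative on polygons, and hence everywhere. By Lemma \ref{lem: rigid}, the sequence is conformal.

In particular, $|f(s)|\rho(s)^{\nu'}$ is asymptotically proportional to $\rho(s)^{\nu'-\beta}$ at scales comparable to $R_k$. So there is $K$ such that, if $R$ is a large record, all points of $[KR,K^2R]$ are records. Hence all large $R$ are records, every sequence is conformal, and $1\in\cN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: conv}]
Take $n_0=n$ and apply Propositions \ref{prop: improve} and \ref{prop: SLE}.
\end{proof}

\section{Explicit expressions for crossing probabilities}
\label{sec: crossing}

Mark $2m$ boundary mid-edges, and consider configurations made of loops and of $m$ paths joining these points, with weight $x^{|\omega|}n^{\#\text{loops}}$. In terms of spins, these are alternating boundary conditions, and the pairing $\varpi$ formed by the paths records which arcs are connected.

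Let $H_\Omega$ be the boundary Poisson kernel, normalized to be $(a-b)^{-2}$ in the half-plane. For $\kappa\le4$, the pure partition functions of multiple SLE$_\kappa$ \cite{BBK,KP} are determined by $\mathcal Z_\emptyset=1$ and the following relation \cite{PW19}. For any link $\{a,b\}$ of $\varpi$,
\begin{equation}
\label{eq: cascade}
\mathcal Z_\varpi(\Omega)=H_\Omega(a,b)^\sigma\,\E\big[\mathcal Z_{\varpi^L}(\Omega^L)\,\mathcal Z_{\varpi^R}(\Omega^R)\big].
\end{equation}
Here $\Omega^{L},\Omega^R$ are the two sides of an SLE$_\kappa$ from $a$ to $b$, and $\varpi^{L},\varpi^R$ are the parts of $\varpi$ in them.

\begin{corollary}
Let $n\in\cN$, and let the marked domains converge in the Carath\'eodory sense to a domain $\Omega$ with $2m$ distinct marked prime ends. Then the probability of the pairing $\varpi$ tends to $\mathcal Z_\varpi(\Omega)/\sum_{\varpi'}\mathcal Z_{\varpi'}(\Omega)$.
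\end{corollary}

For $m=2$, this is the formula in the introduction.

\begin{proof}
Let $(\Omega,a)$ and $(\Omega',a')$ stand for two convergent sequences of marked domains that agree in a conformal neighborhood of a boundary point $b$. Choose one of the two at random, with probabilities proportional to constant multiples of their partition functions. Fix the constants so that both probabilities are $\frac12$ when the path ends at $b$. Lemma \ref{lem: seal} applies to blocks around $b$, with this choice regarded as part of the far side. So the probabilities are close to $\frac12$ also when the path ends at an interior triangle $z$ near $b$.

The sum of $G_\Omega(a,p)$ over the mid-edges of that triangle is asymptotic to $3|F(z)/f(s^z)|$. As $z\to b$, the ratio of the radii of the two states tends to $1$. Since $n\in\cN$, so does the ratio of the two values of $f$. Now (\ref{eq: limit}) gives
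\begin{equation}
\label{eq: G}
\frac{G_{\Omega'}(a',b)}{G_\Omega(a,b)}=(1+o(1))\,\Lambda\,\Big(\frac{H_{\Omega'}(a',b)}{H_\Omega(a,b)}\Big)^\sigma,
\end{equation}
where $\Lambda$ may depend on the mesh but not on $b$.

Taking $\Omega'=\Omega$, we see that the cross-ratios of $G_\Omega$ converge to those of $H_\Omega^\sigma$. If $\Omega'\subset\Omega$ also agree near $a=a'$, we can take $\Lambda=1$. Indeed, as $b\to a$, the left-hand side of (\ref{eq: G}) tends to $1$. This follows from the proof of Lemma \ref{lem: screen}, with $\Omega_1\subset\Omega_2$ small neighborhoods of $a$, and from Lemma \ref{lem: RSW}(ii).

Moreover, $G_{\Omega'}(a,b)\le G_\Omega(a,b)$ if $\Omega\setminus\Omega'$ is attached to one of the two arcs between $a$ and $b$. To see this, make that arc plus. By Lemma \ref{lem: comp}, $G_\Omega(a,b)$ is the $\mu_\Omega$-mean of a decreasing function, and $G_{\Omega'}(a,b)$ is its conditional mean given that $\Omega\setminus\Omega'$ is plus.

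Let $G_\varpi(\Omega)$ be the total weight of the pairing $\varpi$, divided by $Z_\Omega$. Summing over one path gives the exact lattice version of (\ref{eq: cascade}),
$$
G_\varpi(\Omega)=G_\Omega(a,b)\,\E[G_{\varpi^L}(\Omega^L)G_{\varpi^R}(\Omega^R)].
$$
By induction on $m$, the ratio $G_\varpi/\prod_{\{a,b\}\in\varpi}G_\Omega(a,b)$ is at most $1$. By Theorem \ref{thm: conv}, (\ref{eq: G}) and bounded convergence, it tends to $\mathcal Z_\varpi/\prod_{\{a,b\}\in\varpi}H_\Omega(a,b)^\sigma$. The products for different pairings differ by products of cross-ratios, which completes the proof.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem: winding}]
Consider a smooth simple curve in $\D$ that leaves $1$ along the normal and ends at $0$. By Hopf's argument for the Umlaufsatz, its turning is the sum of the increments of the argument seen from its two endpoints. The increment seen from $1$ is zero. Mapping by $\psi_s$ adds $\theta(s)$ to the turning. Apply this to $\gamma$ followed by the geodesic of $\Omega'$ from $a'$ to $0$, whose turning is $W(\gamma)+\theta(s')$. This gives the first assertion.

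For the second, $\psi_s^{-1}(\gamma)$ and each component of $\D\setminus\chi(\D)$ have diameter $O(\eta)$, by Beurling's projection theorem. Thus $t=O(\eta)$, and the branch is $O(\eta)$ at $1$. The boundary arcs of $\D$ and of $\chi(\D)$ between two common boundary points have harmonic measures within $\eta$ of each other. So $\arg(\chi(\zeta)/\zeta)$ has oscillation $O(\eta)$ on $\partial\D$, and the maximum principle applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: RSW}]
Part (i) follows from (D), since each dyadic annulus contains a plus circuit with conditional probability at least $c$.

For (ii), let $\Gamma$ be a curve of least diameter $d'$ joining the sides, and let $z\in\Gamma$. Suppose that a curve of diameter $Kd'$ joins the ends. Every curve joining the sides meets it, so the Euclidean metric on its $d'$-neighborhood shows that $\lambda\le\pi(K+1)^2$. Hence one of the ends cannot be reached from $\Gamma$ inside the disc of radius $c\sqrt\lambda\,d'$ about $z$.

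Let $A$ be the annulus about $z$ with radii $2d'$ and $c\sqrt\lambda\,d'/2$. Let $S$ consist of its vertices that lie between $\Gamma$ and that end and are joined to $\Gamma$ within the disc. Changing the pairing in $\mu_Q^E$ so that the two sides are connected changes probabilities by a factor of at most $n$. After this change, the sides act as a single plus arc in (D), and (i) applies.

For (iii), map $Q$ to a rectangle. The triangles are small in this coordinate. Around the midpoint of each side, take a half-annulus of large fixed modulus. By (ii), it contains a plus path from the side to itself with probability at least $\frac12$. By Koebe's theorem, the two inner half-discs are joined by a chain of at most $C(K)$ large Euclidean discs lying well inside $Q$. By (D), plus circuits along this chain exist with probability at least $c(K)$. The FKG inequality joins these paths.
\end{proof}

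\begin{proof}[Proof of Lemma \ref{lem: Ising}]
At $n=1$, $F$ is the spin fermion of \cite{CS} up to a constant factor. Theorem 5.6 there states the following. For bounded domains whose boundary is straight near $b$, the ratio $F(z)/F(b)$ converges, up to a positive lattice constant, to $(\varphi'(z)/\varphi'(b))^{1/2}$. Here $\varphi$ maps the domain onto a half-plane and $a$ to $\infty$. Since $F(b)=G(a,b)e^{-iW/2}$ with a deterministic $W$, this gives $\arg f\to0$ in polygons.

With the martingale argument of \cite{CDHKS} and the tightness of \cite{KS}, the same theorem gives convergence to SLE$_3$ in such domains. For general domains, cut off small conformal neighborhoods of $a$ and $b$ by bounded crosscuts that contain straight segments, and move the marked points to those segments. Then truncate at a large radius. By Lemmas \ref{lem: seal} and \ref{lem: screen}, this has an arbitrarily small effect on the path away from its endpoints.

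To get (\ref{eq: limit}) for arbitrary states, normalize at $0$ instead of $b$; the straight boundary was needed in \cite{CS} only for the normalization. After a rotation of $F$ and the boundary modification of \cite{CS}, the discrete primitive $\mathcal H=\mathrm{Im}\int F^2dz$ is nonnegative and vanishes on the boundary away from $a$. It is superharmonic on $\T$ and, away from $a$, subharmonic on the hexagonal lattice. Normalize it by $\mathcal H(0)=1$. By \cite[Proposition 3.11 and Theorem 3.12]{CS}, the rescaled functions $\mathcal H$ and $F$ are precompact.

From any vertex $v$, a path along which $\mathcal H\ge\mathcal H(v)$ leads to $a$. If $v$ lies outside a conformal neighborhood of $a$, this path has harmonic measure bounded below, and so $\mathcal H(v)\le C$; see the proof of Harnack's principle in \cite[Appendix]{Izy}. By subharmonicity, every limit of $\mathcal H$ vanishes on the boundary away from $a$. It is therefore the Poisson kernel with pole at $a$, which gives (\ref{eq: limit}).

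For the lower bound, let $\Omega$ be a lattice triangle of side $R$. Sum (\ref{eq: half}) over $\Omega$ and take the real part. For each boundary mid-edge $a$, the sum of $G(a,b)$ over the mid-edges $b$ of the two other sides equals $2/\sqrt3$. Since $G$ is symmetric, pairs with a point within $R/20$ of a corner carry at most about a fifth of the total mass. So some pair away from the corners has $G(a,b)\ge c/R$.

Let $*$ be the reflection in a median that moves the side containing $a$. Let $v$ be a vertex of the hexagonal lattice on the other side of the median from $a$, at distance of order $R$ from the median and from $\partial\Omega$. By \cite[Theorem 5.6]{CS}, the quantities $|F(v)|$, $G(a,b)$ and $G(a,a^*)$ are comparable. By the high-temperature expansion, $G$ is expressed through the correlations of the critical Ising spins $\mathsf s$ on the hexagonal lattice with free boundary conditions. Reflection positivity, Griffiths' inequality and the full-plane two-point exponent $1/4$ \cite{CIM} give
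$$
\langle\mathsf s_a\mathsf s_v\rangle^2\le\langle\mathsf s_a\mathsf s_{a^*}\rangle\langle\mathsf s_v\mathsf s_{v^*}\rangle\le C\,G(a,a^*)\,R^{-1/4}.
$$
The same holds for the neighbors of $v$. Hence $|f(s^v)|\ge c\,G(a,a^*)^{1/2}R^{1/8}\ge cR^{-3/8}$.
\end{proof}

\end{document}
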